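# The lower tail of the capacity of the random walk range in every dimension $d\ge4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_n$ be the range of simple random walk on $\mathbb Z^d$, $d\ge 4$. We determine $\log \mathbb P(\operatorname{Cap}(R_n)\le x)$ up to a factor $1+o(1)$, from moderate deviations below the mean down to any $x\to\infty$. A single variational rate function governs the whole range. This gives the analogue for capacity of the "Swiss cheese" theorem of van den Berg, Bolthausen and den Hollander. It also gives the moderate deviation constants for $d\ge6$, including the critical dimension six, and the free energy of a walk avoiding random interlacements.

## 1. Introduction

Let $S$ be simple random walk on $\mathbb Z^d$, $R_n=\{S_0,\dots,S_n\}$ and $c_n=\mathbb E\operatorname{Cap}(R_n)$. Then $c_n\sim\gamma_dn$ with $\gamma_d>0$ for $d\ge5$ [JO], and $c_n\sim\pi^2n/(8\log n)$ for $d=4$ [ASS1]. Put
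$$\alpha=\frac{d-4}{d-2},\qquad p=\frac d{d-2},\qquad T_n=n\,c_n^{-2/(d-2)}.$$

### Previous results

Adhikari and Okada [AO1] related the Green's function interaction of two Brownian motions in $\mathbb R^4$ to a generalized Gagliardo–Nirenberg constant $\tilde\kappa(4,2)$. Their motivation was the probability $\mathbb P(\operatorname{Cap}(R_n)\le c_n-\zeta)$. The best results on its negative logarithm are the following.

* For $d=4$, exact asymptotics are known when $n/\log^2n\ll\zeta\ll n/(\log n\log\log n)$, by Adhikari–Okada [AO2] and Adhikari–Park [AP].
* For $d=5$, exact asymptotics are known in the Gaussian regime and when $\sqrt n(\log n)^{3/4}\ll\zeta\ll n/\log^4n$ [AP].
* For $\zeta\le\epsilon n$, Asselah and Schapira [AS1] found the order of magnitude. It is $(\zeta^2/n)^{1/3}$ for $d=5$, $\zeta\ge n^{5/7}\log n$, and $\zeta^\alpha$ for $d\ge7$, $\zeta\ge n^{1-2/d}\log n$. For $d=6$ their bounds differ by a factor $\log(n/\zeta)$.

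For the volume of the Wiener sausage, the rate function on the scale of the mean was found in [BBH]. For the capacity, to my knowledge, not even the existence of such a rate function was known in any dimension $d\ge4$, and no non-Gaussian constant was known for $d\ge6$.

### New results

Let $E(u)=\frac1{2d}\int_{\mathbb R^d}|\nabla u|^2$, and let $\dot H^1$ be the completion of $C_c^\infty$ under $E$. Let $g(x)=a_d|x|^{2-d}$ be the Green's function of $-\Delta/(2d)$. With $F(u)=1-(1-u)_+^2$, define
$$D(\varphi)=\sup_{u\in\dot H^1,\ u\ge0}\Big\{\int\varphi^2F(u)-E(u)\Big\},$$
$$J(t)=\inf\{E(\varphi):\ \varphi\in H^1,\ \|\varphi\|_2\le1,\ D(\varphi)\ge t\},\qquad 0<t<1 .$$
One should think of $\varphi^2$ as an occupation density. Then $\int\varphi^2-D(\varphi)$ is the scattering length of the potential $\varphi^2$, so $D(\varphi)$ is the capacity lost through screening.

**Theorem 1.** Let $d\ge4$. There is $b=b(d)$ with the following property. Set
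$$\Delta_n=\begin{cases}n(\log\log n)^b/\log^2n,&d=4,\\ n^{5/7}(\log n)^b,&d=5,\\ n^{1-2/d}(\log n)^b,&d\ge6.\end{cases}$$
For every sequence $x_n\to\infty$ with $x_n\le c_n-\Delta_n$,
$$\log\mathbb P\big(\operatorname{Cap}(R_n)\le x_n\big)\sim-T_n\,J(1-x_n/c_n).$$

Let $\mathcal H(\varphi)=\iint\varphi^2(x)g(x-y)\varphi^2(y)\,dx\,dy$ and
$$K_d=\inf_{\|\varphi\|_2=1}\frac{E(\varphi)}{\mathcal H(\varphi)^{2/(d-2)}}\quad(d\le6),\qquad K_d=\inf_{\varphi\in H^1,\,D(\varphi)\ge1}E(\varphi)\quad(d\ge7).$$
Let $\lambda_*$ be the principal Dirichlet eigenvalue of $-\Delta/(2d)$ in the ball of radius $a_d^{1/(d-2)}$. This ball has capacity one with respect to $E$.

**Theorem 2.** We have $K_d\in(0,\infty)$, and:

(a) $J$ is finite, positive, nondecreasing and continuous. For each $t_0<1$ there is $C$ such that $J((1+\delta)t)\le(1+C\delta)J(t)$ for $t\le t_0$ and $0<\delta\le1/C$.

(b) For $4\le d\le6$, $J(t)\ge K_dt^{2/(d-2)}$, and the ratio tends to $1$ as $t\to0$. Moreover $K_6=(2\pi^3/15)^{1/2}$.

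(c) For $d\ge7$, $J(t)\ge K_dt^\alpha$, with *equality* for all sufficiently small $t$.

(d) $J(t)\sim\lambda_*(1-t)^{-2/(d-2)}$ as $t\to1$.

The next statement follows at once.

**Corollary 3.**

(i) For $t\in(0,1)$, $T_n^{-1}\log\mathbb P(\operatorname{Cap}(R_n)\le(1-t)c_n)\to-J(t)$. For $d=4$ this probability is $n^{-8J(t)/\pi^2+o(1)}$.

(ii) If $\Delta_n\le\zeta=o(c_n)$, then
$$-\log\mathbb P(\operatorname{Cap}(R_n)\le c_n-\zeta)\sim\begin{cases}64\pi^{-4}K_4\,\zeta\log^2n/n,&d=4,\\ \gamma_5^{-4/3}K_5\,(\zeta^2/n)^{1/3},&d=5,\\ \gamma_6^{-1}(2\pi^3\zeta/15)^{1/2},&d=6,\\ \gamma_d^{-1}K_d\,\zeta^\alpha,&d\ge7.\end{cases}$$

(iii) If $1\ll x_n\ll c_n$, then $-\log\mathbb P(\operatorname{Cap}(R_n)\le x_n)\sim\lambda_*nx_n^{-2/(d-2)}$.

Since $K_4=\tilde\kappa(4,2)^{-4}/32$, the constant of [AO1, AO2] is the slope of $J$ at the origin. For $d=4,5$, Theorem 1 and [AP] together cover the whole non-Gaussian regime. For $d\ge7$ the tail is Gaussian when $\sqrt n\ll\zeta\ll n^{1-2/d}/\log n$ [AS1], so $\Delta_n$ is optimal up to logarithms. We do not treat that logarithmic crossover window.

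The quantity $Z_n(u)=\mathbb Ee^{-u\operatorname{Cap}(R_n)}$ is the annealed probability that the walk avoids random interlacements at level $u$. This model is discussed in [AS1, Bo].

**Corollary 4.** For fixed $u>0$,
$$\log Z_n(u)\sim-\frac d2\,u^{2/d}\Big(\frac{2\lambda_*n}{d-2}\Big)^{1-2/d}.$$
For fixed $\beta>0$,
$$T_n^{-1}\log Z_n(\beta T_n/c_n)\to-\inf_{0<t<1}\{\beta(1-t)+J(t)\}.$$
This limit equals $-\beta$ exactly when $\beta\le\beta_c:=\inf_tJ(t)/t\in(0,\infty)$. For $d=4$, $\beta_c=K_4$.

### Method

We cut the path into blocks and treat them as small conductors, as in the homogenization theory of Kac [K] and Cioranescu–Murat [CM]. Optimizing their charges shows that a small capacity forces a linear functional of the path, built from a random potential, to be large. The main step replaces this potential by a minorant from a small deterministic family. This works on all spatial scales at once, which is what the scale-invariant case $d=6$ requires.

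## 2. Standard facts

Let $P$ be the transition operator, $p_k(x)=\mathbb P(S_k=x)$, $G=\sum_kp_k$ and $\mathcal E(\psi)=\langle\psi,(1-P)\psi\rangle$. We use (see [LL])
$$p_k(x)\le Ck^{-d/2}e^{-c|x|^2/k},\qquad\mathbb P\big(\max_{j\le k}|S_j|>r\big)\le Ce^{-cr^2/k},\qquad G(x)\sim g(x).$$
The equilibrium measure $e_A$ of a finite set $A$ gives $x\in A$ the probability of never returning to $A$ from $x$. Its mass is $\operatorname{Cap}(A)=\mathcal E(Ge_A)$. We have $Ge_A\le1$ with equality on $A$, and $e_A\le e_{A'}$ on $A'$ if $A'\subset A$. Capacity is monotone and subadditive, and
$$\operatorname{Cap}(A)=\max_\mu\{2\mu(A)-\langle\mu,G\mu\rangle\}=\inf_w\mathcal E(w).\tag{2.1}$$
Here $\mu$ is a measure on $A$, and $w$ is finitely supported with $w\ge1$ on $A$.

The variance of $\operatorname{Cap}(R_m)$ is $O(m^2/\log^4m)$ for $d=4$ [ASS2], $O(m\log m)$ for $d=5$ [Sch], and $O(m)$ for $d\ge6$ [ASS1]. Besides the asymptotics of $c_n$, these are the only results on $\operatorname{Cap}(R_n)$ that we use.

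Finally, if $X_i\in[0,1]$ is adapted to a filtration $(\mathcal F_i)$, then
$$\mathbb P\Big(\sum X_i\ge2\sum\mathbb E[X_i|\mathcal F_{i-1}]+a\Big)\le e^{-a}.\tag{2.2}$$
This follows from $e^x\le1+2x$ on $[0,1]$ and Markov's inequality.

## 3. The rate function: proof of Theorem 2

**Scaling.** The map $\varphi\mapsto r^{-1}\varphi(\cdot/r)$ multiplies $\|\varphi\|_2^2$ and $D$ by $r^{d-2}$, and $E$ by $r^{d-4}$. Hence
$$\inf\{E(\varphi):\|\varphi\|_2^2\le a,\ D(\varphi)\ge\zeta\}=a^\alpha J(\zeta/a).\tag{3.1}$$
Taking $\zeta=1$ and $a=1/t$ shows that $J(t)/t^\alpha$ is nondecreasing. For $d\ge7$ its limit at $0$ is $K_d$. The dilation $\varphi_r=r^{d/2}\varphi(r\,\cdot)$ preserves the $L^2$ norm, and
$$E(\varphi_r)=r^2E(\varphi),\qquad D(\varphi_r)=\sup_u\Big\{\int\varphi^2F(u)-r^{2-d}E(u)\Big\}.\tag{3.2}$$

**Two estimates.** By the Riesz representation theorem, $\int\varphi^2(2u-u^2)-E(u)$ has a maximizer $u$. Truncation shows that $0\le u\le1$ and that the maximum is $D(\varphi)$. Comparing $u$ with its multiples gives
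$$D(\varphi)=\int\varphi^2u=E(u)+\int\varphi^2u^2.\tag{3.3}$$
For any $0\le u\le1$ and $k\ge4/(d-2)$, the Hölder and Sobolev inequalities give
$$\int\varphi^2u^k\le\|\varphi\|_{2p}^2\Big(\int u^{2p}\Big)^{2/d}\le CE(\varphi)E(u)^{2/(d-2)}.\tag{3.4}$$

**Proof of (d).** Let $\eta=1-t$. Take for $\varphi$ the normalized principal eigenfunction of the ball of capacity $\eta$, and for $u$ its equilibrium potential. This gives $J(t)\le\lambda_*\eta^{-2/(d-2)}$, so $J$ is finite.

Conversely, take an admissible $\varphi$ and dilate it with $r=\eta^{1/(d-2)}$. We obtain $\psi=|\varphi_r|$ and $0\le u\le1$ with
$$\|\psi\|_2^2\ge1-\eta,\qquad E(u)\le1,\qquad\int\psi^2(1-u)^2\le\eta.$$
Let $O=\{u>1-\delta\}$. By the Pólya–Szegő inequality, $|O|$ is at most the volume of the ball of capacity $(1-\delta)^{-2}$. Also $\int_{O^c}\psi^2\le\eta/\delta^2$. So $(\psi-\delta)_+$ is nonzero on a set of volume at most $|O|+\eta/\delta^4$, and its $L^2$ norm is at least $(1-\eta-\eta/\delta^2)^{1/2}-\delta|O|^{1/2}$. Apply the Faber–Krahn inequality, and let $\eta\to0$ and then $\delta\to0$. This gives $\liminf\eta^{2/(d-2)}J(1-\eta)\ge\lambda_*$.

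**Proof of (b).** We have
$$D(\varphi)\le\mathcal H(\varphi)=\sup_u\Big\{2\int\varphi^2u-E(u)\Big\}=\sup_u\frac{(\int\varphi^2u)^2}{E(u)}.$$
The Hardy–Littlewood–Sobolev (HLS) and Gagliardo–Nirenberg–Sobolev inequalities give $\mathcal H(\varphi)\le CE(\varphi)^{(d-2)/2}\|\varphi\|_2^{6-d}$, so $K_d>0$. Since $d\le 6$, homogeneity gives $E(\varphi)\ge K_d\mathcal H(\varphi)^{2/(d-2)}$ whenever $\|\varphi\|_2\le1$. This proves the lower bound on $J$.

By dilation and density, for each $\delta>0$ there are $\varphi,v\in C_c^\infty$ with $v\ge0$ and
$$\|\varphi\|_2\le1,\qquad2\int\varphi^2v-E(v)>1,\qquad E(\varphi)\le(1+\delta)K_d.\tag{3.5}$$
Taking $r^{d-2}=t$ and $u=tv$ in (3.2) gives $D(\varphi_r)\ge t$ for small $t$. This proves the asymptotics.

For $d=6$, the sharp Sobolev inequality of Aubin and Talenti reads $E(u)\ge\mathsf S\|u\|_3^2$ with $\mathsf S=2(\pi^3/60)^{1/3}$. Equality holds for $(1+|x|^2)^{-2}\in H^1$. Therefore $\int\varphi^2u\le\mathsf S^{-3/2}E(\varphi)E(u)^{1/2}$, with equality when $\varphi$ and $u$ are positive multiples of this function. So $K_6=\mathsf S^{3/2}=(2\pi^3/15)^{1/2}$.

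**Proof of (c).** By (3.3) and (3.4) with $k=1$, $E(\varphi)\ge cD(\varphi)^\alpha$. So $K_d>0$. By (3.1), it remains to show that the infimum defining $K_d$ is attained in $H^1$.

Take $\varphi_j\ge0$ and $0\le u_j\le1$ with $E(\varphi_j)\to K_d$ and $\int\varphi_j^2F(u_j)\ge1+E(u_j)$. By (3.4), $E(u_j)$ is bounded. By rearrangement we may assume that both functions are symmetric decreasing, and then both are at most $C|x|^{1-d/2}$. By Helly's theorem, a subsequence converges a.e. and weakly in $\dot H^1$ to a pair $(\varphi,u)$. The function $|x|^{2-d}\min(1,|x|^{1-d/2})$ is integrable because $d>6$. Dominated convergence and lower semicontinuity therefore give
$$E(\varphi)\le K_d,\qquad\int\varphi^2F(u)\ge1+E(u).$$

Since $F(u)\in L^{d/2}\cap L^\infty$ and $H^1$ is dense in $\dot H^1$, $\varphi$ minimizes $E$ over $\dot H^1$ under the last constraint. Thus $\varphi=g*(V\varphi)$, where $V$ is a multiple of $F(u)$. For a large ball $B$, HLS shows that $\psi\mapsto g*(V1_{B^c}\psi)$ is a strict contraction on both $L^2$ and $L^{2p}$, and that $g*(V1_B\varphi)\in L^2\cap L^{2p}$. The Neumann series gives $\varphi\in L^2$.

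**Proof of (a).** Only the last inequality remains, and it implies continuity. For $t\le t_0$ we have $J(t)\le Ct^\alpha$. Let $\varphi$ be admissible with $E(\varphi)\le2J(t)$, and let $u$ be its maximizer. By (3.3) and (3.4) with $k=2$,
$$t\le E(u)+Ct^\alpha E(u)^{1-\alpha}.$$
Hence $E(u)\ge ct$. By (3.2), $J\big(t+ct(1-r^{2-d})\big)\le r^2J(t)$ for $r\ge1$ close to $1$. ∎

## 4. Blocks

Write $t=1-x_n/c_n$, $\zeta=tc_n$, $\gamma=c_n/n$ and $s=T_nJ(t)$. Passing to subsequences, we may assume $t\to t_\infty\in[0,1]$. **In Sections 4–6 we assume $t_\infty<1$.**

Constants may depend on $d$ and $t_\infty$, and all $o(\cdot)$ bounds are deterministic. An event is *negligible* if $s^{-1}$ times the logarithm of its probability tends to $-\infty$.

Let $L=\log n$ for $d\ge5$ and $L=\log\log n$ for $d=4$. Define
$$\omega=L^{8d},\quad Z=\omega s,\quad m=\lfloor tn/Z\rfloor,\quad N=\lceil n/m\rceil,$$
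$$\ell=\sqrt m,\quad\rho=L^2\ell,\quad q=c_m\ell^{2-d},\quad\varepsilon=q+1/m.$$
Theorem 2 gives the following orders of magnitude.

| | $s$ | $\omega m$ | $q$ |
|---|---|---|---|
| $d=4$ | $t\log n$ | $n/\log n$ | $1/\log n$ |
| $d=5$ | $(nt^2)^{1/3}$ | $(n^2t)^{1/3}$ | $m^{-1/2}$ |
| $d\ge6$ | $(tn)^\alpha$ | $(tn)^{2/(d-2)}$ | $m^{2-d/2}$ |

Consequently
$$c_m\sim\gamma m,\quad tN\sim Z,\quad\zeta\sim Zc_m,\quad\log N\le CL,\quad qs\le C\omega^{(d-4)/2}.\tag{4.1}$$
For any prescribed $B$, the hypothesis $\zeta\ge\Delta_n$ with $b$ large enough gives
$$s\ge L^B,\qquad\varepsilon N\le L^{-B}Z.\tag{4.2}$$
Indeed, $\varepsilon/t$ has order $(t\log n)^{-1}$, $\omega^{1/2}n^{-1/3}t^{-7/6}$ and $\omega n^{-2/(d-2)}t^{-p}$ in the three cases. We need (4.2) for one value of $B$ depending only on $d$, and this fixes $b$.

For $0\le i<N$ put
$$A_i=\{S_{im},\dots,S_{(i+1)m}\},\quad y_i=S_{im},\quad e_i=e_{A_i},\quad\kappa_i=\operatorname{Cap}(A_i),\quad I_{ij}=\frac{\langle e_i,Ge_j\rangle}{c_m}.$$
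The $\kappa_i$ are i.i.d. with mean $c_m$ and variance at most $C\varepsilon c_m^2$. Call $i$ *regular* if $|\kappa_i-c_m|\le c_m/L$ and $A_i\subset B(y_i,L\ell)$.

**Lemma 5.** $\mathbb EI_{i,i+1}\le CL\varepsilon$, and $\mathbb EI_{i,i+k}\le Cqk^{1-d/2}$ for $k\ge2$.

*Proof.* We have $\sup_z\mathbb EG(z+S_k)\le C(1+k)^{1-d/2}$. So if $A,A'$ are the ranges over two time intervals separated by a gap $k$, independence of increments gives
$$\mathbb E\langle e_A,Ge_{A'}\rangle\le C(1+k)^{1-d/2}\,\mathbb E\operatorname{Cap}(A)\,\mathbb E\operatorname{Cap}(A').$$
This proves the second claim.

For $d\ge5$, bound $e_i$ by the occupation measure of block $i$. Then $c_m\mathbb EI_{i,i+1}\le C\sum_{j,k=0}^m(1+j+k)^{1-d/2}$. This is $O(\sqrt m)$ for $d=5$ and $O(\log m)$ for $d\ge6$, as required.

For $d=4$, cut both blocks, starting from their common endpoint, into pieces of length $m'=\lceil m/\log^2m\rceil$, the last ones possibly shorter. Bound $e_i$ and $e_{i+1}$ by the sums of the equilibrium measures of their pieces. The two touching pieces contribute at most $c_{m'}$. Thus
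$$c_m\mathbb EI_{i,i+1}\le c_{m'}+Cc_{m'}^2\sum_{\substack{0\le j,k\le m/m'\\ j+k\ge1}}\frac1{(j+k)m'}\le\frac{Cm}{\log^2m}.\qquad∎$$

**Lemma 6.** Outside a negligible event:

(a) $\max_{k\le Nm}|S_k|\le N\ell$ and $\max_i\kappa_i\le Cc_m$;

(b) $\sum_i\kappa_i=c_n+o(\zeta)$;

(c) only $o(Z)$ indices are irregular.

*Proof.* (a) The first bound fails with probability at most $Ce^{-cN}$, and $N\ge\omega s$. The second is deterministic for $d\ge5$. For $d=4$, cut a block into $k=\lceil\log^4n\rceil$ pieces of length at most $\lceil m/k\rceil$. Since $kc_{\lceil m/k\rceil}\sim c_m$, subadditivity and Hoeffding's inequality give $\mathbb P(\kappa_i>2c_m)\le e^{-c\log^2n}$. This suffices because $s\le C\log n$.

(b) By subadditivity, (2.1) with $\mu=\sum e_i$, and Lemma 5,
$$Nc_m\ge c_n\ge c_{Nm}-c_m\ge Nc_m-CL\varepsilon Nc_m-c_m=Nc_m-o(\zeta).$$
Truncating each $\kappa_i$ at the level in (a) changes the mean of the sum by $o(1)$. Since $\varepsilon N\le Z$, Bernstein's inequality shows that the truncated sum deviates from its mean by more than $Zc_m/L$ with probability at most $2e^{-cZ/L^2}$.

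(c) An index is irregular with probability at most $CL^2\varepsilon+Ce^{-cL^2}$. Apply (2.2) with $a=Ls$. ∎

Next we control the density of blocks on all scales. Let $\mathcal R=\{2^k\rho:0\le k\le\lceil\log_2N\rceil+1\}$, so $|\mathcal R|\le CL$. For $r\in\mathcal R$ and $z\in\mathbb Z^d$ put
$$Q_r(z)=rz+[-r,2r)^d,\qquad M_r(z)=(\ell/r)^2\,\#\{i:y_i\in Q_r(z)\}.$$
Write $M_{r,j}=M_r(z)$ for the $z$ with $y_j\in rz+[0,r)^d$. At most $(r/\ell)^2M_{r,j}$ indices $i$ satisfy $|y_i-y_j|\le r$.

The next lemma adapts a folding estimate of Asselah and Schapira [AS2]. It uses their idea of extracting a sparse subset before taking a union bound.

**Lemma 7.** Outside a negligible event, for all $r\in\mathcal R$, $M\ge L^2$ and $M_0>0$,
$$\#\{z:M_r(z)\ge M\}\le(Ls/M)^p,\tag{4.3}$$
$$\sum_j\min(M_{r,j},M_0)\le CL^3\big(N+(r/\ell)^2s^pM_0^{2-p}\big).\tag{4.4}$$

*Proof.* Take any set of $k$ points of $\mathbb Z^d$, and let $k'=\lceil k^{1/p}\rceil$. For every $z'$, the sum of $(1+|z-z'|)^{2-d}$ over the set is at most $Ck^{2/d}$. So for $2k'$ independent uniform samples from the set, $\sum_{a,a'}(1+|z_a-z_{a'}|)^{2-d}$ has mean at most $Ck'$. Choose a realization with at most this value and keep the $k'$ smallest row sums. We obtain a list $z_1,\dots,z_{k'}$ from the set, possibly with repetitions, such that
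$$\max_a\sum_{a'}(1+|z_a-z_{a'}|)^{2-d}\le C.$$

Fix such a list and let $f=\sum_a1_{Q_r(z_a)}$. The heat kernel bound gives $\sum_{i\ge1}p_{im}(x)\le Cm^{-1}(\ell+|x|)^{2-d}$. Hence $\mathbb E_x\sum_{i\ge0}f(S_{im})\le C(r/\ell)^2$ for $x$ in the support of $f$, and then for all $x$ by the strong Markov property. By the Markov property, the $j$-th moment of this sum is at most $j!\,(Cr^2/\ell^2)^j$. Therefore
$$\mathbb P\big(M_r(z_a)\ge M\text{ for all }a\big)\le2e^{-ck'M}.$$

On the event of Lemma 6(a) there are at most $(CN)^{dk'}\le e^{CLk'}$ relevant lists. So for $M\ge L^2$, the probability that this event holds and that $k$ points have $M_r(z)\ge M$ is at most $e^{-cMk^{1/p}}$. Apply this with $M=\max(L^2,Lsk^{-1/p})$, and sum over $r\in\mathcal R$ and $k\le3^dN$. This proves (4.3).

In (4.4), the indices with $M_{r,j}<L^2$ contribute at most $L^2N$. For each of the $O(L)$ values $M=2^kL^2\le N$, those with $M\le M_{r,j}<2M$ contribute at most
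$$2M(r/\ell)^2(Ls/M)^p\min(2M,M_0)\le4L^2(r/\ell)^2s^pM_0^{2-p},$$
because $1<p\le2$. ∎

We now show that interactions at distances below $\rho$ do not matter. Let $G'(x)=G(x)1_{\{|x|\le2\rho\}}$. For $1\le i<N$ define
$$X_i=\min\Big\{1,\ I_{i,i-1}+c_m^{-1}\sum_j\langle e_i,G'e_j\rangle\Big\},$$
where the sum is over regular $j\le i-2$ with $|y_j-y_{i-1}|\le2\rho$.

**Lemma 8.** Outside a negligible event, $\sum_iX_i=o(Z)$.

*Proof.* Let $\mathcal F_i=\sigma(S_k:k\le im)$. Since $p_m\le C\ell^{-d}$, we have $\mathbb E[e_i(x)|\mathcal F_{i-1}]\le C\ell^{-d}c_m$ for every $x$. Also $\sum_xG'(x)\le C\rho^2$. So each $j$ in the sum contributes at most $CL^4q$ in conditional mean. With Lemma 5,
$$\mathbb E[X_i|\mathcal F_{i-1}]\le CL\varepsilon+CL^8q\min(M_{2\rho,i-1},1/q).$$
By (4.4), (4.1) and (4.2), outside a negligible event the sum of these bounds is at most
$$CL^{15}\big(\varepsilon N+s(qs)^{2/(d-2)}\big)\le CL^{15}\big(\varepsilon N+Z\omega^{-2/(d-2)}\big)=o(Z).$$
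Since $X_i$ is $\mathcal F_{i+1}$-measurable, we conclude by applying (2.2) with $a=Ls$ to the even and the odd indices separately. ∎

Let $\Omega$ be the event on which the conclusions of Lemmas 6–8 hold. Its complement is negligible.

## 5. The upper bound

In Steps 1 and 2 we work on $\Omega\cap\{\operatorname{Cap}(R_n)\le c_n-\zeta\}$.

### Step 1. A potential that witnesses the small capacity

Let $\mathcal G$ be the set of $i\ge1$ such that $i$ and $i-1$ are regular and $X_i<1$. It omits only $o(Z)$ indices, so $\sum_{\mathcal G}\kappa_i=c_n+o(\zeta)$. By the definition of $X_i$,
$$\sum_{\substack{i\ne j\in\mathcal G\\|y_i-y_j|\le\rho}}\langle e_i,Ge_j\rangle\le2c_m\sum_iX_i=o(\zeta).\tag{5.1}$$
Put $g_\rho(x)=a_d\max(|x|,\rho)^{2-d}$. There is a deterministic $\beta=1+o(1)$ such that
$$\langle e_i,Ge_j\rangle\le\beta\kappa_i\kappa_jg_\rho(y_i-y_j)\qquad(i,j\in\mathcal G,\ |y_i-y_j|>\rho).\tag{5.2}$$

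Let $w\in[0,\infty)^{\mathcal G}$ maximize
$$\Phi(w)=\sum_i\kappa_i(2w_i-w_i^2)-\beta\sum_{i,j}w_iw_j\kappa_i\kappa_jg_\rho(y_i-y_j).$$
Set $\nu_j=\beta w_j\kappa_j$, $\nu=\sum_j\nu_j\delta_{y_j}$ and $u=g_\rho*\nu$. The first-order conditions say $w_i=(1-u(y_i))_+$. In particular $w_i\le1$, $\nu_j\le2c_m$ and $w_i^2=1-F(u(y_i))$. They also give $w_iu(y_i)=w_i(1-w_i)$, whence
$$\Phi(w)=\sum_i\kappa_iw_i^2+\beta^{-1}\int u\,d\nu.$$

By Newton's theorem $g_\rho=g*\varsigma$, where $\varsigma$ is the uniform probability on the sphere of radius $\rho$. Since $u$ is superharmonic,
$$E(u)=\int(\varsigma*u)\,d\nu\le\int u\,d\nu.$$
Now use (2.1) with $\mu=\sum w_ie_i$, together with (5.1) and (5.2). We get
$$\operatorname{Cap}(R_n)\ge\operatorname{Cap}(R_{Nm})-Cc_m\ge\Phi(w)-o(\zeta).$$
Since $\operatorname{Cap}(R_n)\le c_n-\zeta$, it follows that
$$\sum_{i\in\mathcal G}\kappa_iF(u(y_i))\ge(1-o(1))\big(\zeta+E(u)\big).\tag{5.3}$$

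### Step 2. Compressing the potential

Let $\theta=\omega^{-2d}$. For $j\in\mathcal G$, let $r_j$ be the least $r\in\mathcal R$ with $M_{r,j}\ge\theta s$, and put $r_j=\infty$ if there is none. If $r_j<\infty$, let $\Pi_j$ be the cube containing $y_j$ in the grid of mesh $r_j/L$. For each cube $\Pi$ that occurs, let $\nu_\Pi$ be $\sum_{j:\Pi_j=\Pi}\nu_j$ rounded down to a multiple of $c_m/N$. Define
$$v(x)=\sum_\Pi\nu_\Pi\inf_{y\in\Pi}g_\rho(x-y).$$
Then $0\le v\le u$, and
$$v(x')\ge(1+|x-x'|/\rho)^{2-d}\,v(x).\tag{5.4}$$

*There are few possible $v$.* We have $\theta s\ge L^2$ by (4.2). By (4.3), at most $CL^{d+1}(L/\theta)^p$ cubes occur. Each cube and its weight can be chosen in at most $e^{CL}$ ways. Hence $v$ belongs to a deterministic family $\mathcal V$ of functions satisfying (5.4), with
$$\log|\mathcal V|\le L^{C(d)}=o(s).\tag{5.5}$$

*Little is lost in passing from $u$ to $v$.* For $i,j\in\mathcal G$ let $r_{ij}$ be the least $r\in\mathcal R$ with $|y_i-y_j|\le r$. Then $r_{ij}/2<\max(|y_i-y_j|,\rho)\le r_{ij}$. If $r_{ij}\ge r_j$, $x\in A_i$ and $y\in\Pi_j$, then $|x-y_i|+|y-y_j|\le Cr_{ij}/L$. Therefore
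$$u(y_i)\le(1+C/L)v(x)+\xi_i\quad(x\in A_i),\qquad\xi_i=Cq+Cc_m\sum_{j:\,r_{ij}<r_j}r_{ij}^{2-d}.\tag{5.6}$$
The term $Cq$ accounts for the rounding.

If $r<r_j$ then $M_{r,j}<\theta s$. Thus
$$\sum_i\xi_i\le CqN+C\sum_{r\in\mathcal R}U_r,\qquad U_r=q(r/\ell)^{4-d}\sum_j\min(M_{r,j},\theta s).$$
Write $k=r/\ell\ge1$. Combining (4.4) with the trivial bound $\theta sN$ on the last sum gives
$$U_r\le CL^3qN+CL^3\,q\min\{k^{6-d}\theta^\alpha s^2,\ k^{4-d}\theta sN\}.$$
We bound $q\min\{\cdots\}$ using the table and (4.1).

* For $d=4$, the second entry gives $\theta qsN\le C\theta Z$.
* For $d=5$, the geometric mean gives $\theta^{2/3}qs^{3/2}N^{1/2}\le C\theta^{2/3}Z$.
* For $d\ge6$, the first entry gives $\theta^{1/2}qs^2\le C\theta^{1/2}\omega^{d/2}Z$.

Each of these is at most $CZ/\omega$. Since $|\mathcal R|\le CL$, we obtain $\sum_i\xi_i=o(Z)$.

On $[0,\infty)$ the function $F$ is nondecreasing, concave and $2$-Lipschitz, with $F(0)=0$. So (5.6) yields
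$$F(u(y_i))\le(1+C/L)F(v(S_k))+2\xi_i\qquad\text{for }im\le k<(i+1)m.$$
Insert this in (5.3) and use $\kappa_i\le(1+o(1))\gamma m$. The times $k\ge n$ contribute $O(c_m)=o(\zeta)$. With $E_*(v)=\inf\{E(u'):u'\in\dot H^1,\ u'\ge v\}\le E(u)$, we conclude that
$$\gamma\sum_{k<n}F(v(S_k))\ge(1-o(1))\big(\zeta+E_*(v)\big)\quad\text{for some }v\in\mathcal V.\tag{5.7}$$

### Step 3. The cost of a fixed potential

Fix a small $\delta>0$ and $v\in\mathcal V$. All estimates below are uniform in $v$. Put
$$f=F(v),\qquad Y=(1-3\delta)\frac{\zeta+E_*(v)}\gamma,\qquad\sigma=(1-4\delta)\,T_nJ((1-4\delta)t).$$
Then $Y\ge c\,\omega ms$, and $(1-C\delta)s\le\sigma\le s$ by Theorem 2(a).

**Claim.** For large $n$, if $\psi\in\ell^2(\mathbb Z^d)$ satisfies $\|\psi\|_2^2\le n$ and $\langle f,\psi^2\rangle\ge Y$, then $\mathcal E(\psi)\ge\sigma$.

Suppose that $\mathcal E(\psi)<\sigma$. Let $\varphi$ be the multilinear interpolation of $\psi$ on unit cubes. Jensen's inequality gives
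$$\|\varphi\|_2^2\le n,\qquad E(\varphi)\le\mathcal E(\psi),\qquad\|\varphi-\psi(\lfloor\cdot\rfloor)\|_2^2\le C\mathcal E(\psi)=o(Y).$$
By concavity $f$ also satisfies (5.4), and $0\le f\le1$. Hence $\int f\varphi^2\ge(1-o(1))Y$.

So $\tilde\varphi=(\gamma/(1-4\delta))^{1/2}\varphi$ satisfies $\int\tilde\varphi^2F(u')\ge\zeta+E_*(v)$ for every $u'\ge v$. Thus $D(\tilde\varphi)\ge\zeta$, while $\|\tilde\varphi\|_2^2\le c_n/(1-4\delta)$. Since $T_n=c_n^\alpha/\gamma$, (3.1) gives $E(\varphi)\ge\sigma$. This contradiction proves the claim.

We next find a small Lagrange multiplier. The map $V\mapsto\mathcal E(\sqrt V)$ is convex. So
$$\mathcal K=\{(z,e):\ z\le\langle f,\psi^2\rangle\text{ and }e\ge\mathcal E(\psi)\text{ for some }\psi\ge0\text{ with }\|\psi\|_2^2\le n\}$$
is convex. By the claim it misses the quadrant $\{z>Y,\ e<\sigma\}$. By separation there is $\lambda_1\in[0,\infty]$ with $\lambda_1(z-Y)\le e-\sigma$ on $\mathcal K$, where $\lambda_1=\infty$ means that $z\le Y$ on $\mathcal K$.

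Let $\lambda=\min\{\lambda_1,\sigma/(\delta Y)\}$, so that $\lambda m\to0$. Then
$$\lambda z-e\le\Theta:=\lambda(1+\delta)Y-\sigma\quad\text{on }\mathcal K.\tag{5.8}$$
Indeed, this is clear if $\lambda=\lambda_1$ or if $z>Y$. In the remaining case $\lambda z-e\le\lambda Y=\Theta$. Taking $(z,e)=(0,0)$ shows $\Theta\ge0$.

The symmetric operator $\mathcal T=(1-\lambda f)^{-1/2}P(1-\lambda f)^{-1/2}$ has a nonnegative kernel. By (5.8),
$$\|\mathcal T\|=\sup_{\psi\ge0,\ \|\psi\|_2^2=n}\frac{n-\mathcal E(\psi)}{n-\lambda\langle f,\psi^2\rangle}\le1+\frac\Theta{(1-\lambda)n}.$$
Use $e^{\lambda f}\le(1-\lambda f)^{-1}$, the Markov property at time $m$, and $\|p_m\|_2^2\le C\ell^{-d}$. This gives
$$\mathbb E\big[e^{\lambda\sum_{k<n}f(S_k)};\,|S_n|\le N\ell\big]\le Ce^{\lambda m}\|p_m\|_2\,\|\mathcal T\|^{n-m}(N\ell)^{d/2}\le CN^{d/2}e^{\Theta/(1-\lambda)}.$$
For large $n$ we have $(1+\delta)/(1-\lambda)\le1+2\delta$. Markov's inequality then gives
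$$\mathbb P\Big(\sum_{k<n}f(S_k)\ge(1+2\delta)Y,\ |S_n|\le N\ell\Big)\le CN^{d/2}e^{-\sigma}.$$

Since $(1+2\delta)(1-3\delta)<1-\delta$, (5.7) and a union bound give
$$\mathbb P(\operatorname{Cap}(R_n)\le c_n-\zeta)\le\mathbb P(\Omega^c)+C|\mathcal V|N^{d/2}e^{-(1-C\delta)s}.$$
By (5.5), and because $\delta$ is arbitrary, this probability is at most $e^{-(1-o(1))s}$.

## 6. The lower bound

We use the classical Donsker–Varadhan lower bound in the following form. Let $0\ne\varphi\in C_c^\infty$, $f\in C_c$ and $\eta>0$. If $\Lambda\to\infty$ and $\tau/\Lambda^2\to\infty$, then
$$\liminf\frac{\Lambda^2}\tau\log\mathbb P\Big(\frac1\tau\sum_{k<\tau}f(S_k/\Lambda)>\frac{\int f\varphi^2}{\|\varphi\|_2^2}-\eta\Big)\ge-\frac{E(\varphi)}{\|\varphi\|_2^2}.\tag{6.1}$$

To deduce this from the Brownian statement, normalize $\|\varphi\|_2=1$ and let $W$ be Brownian motion with generator $\Delta/(2d)$. Apply the lower bound of [DV] in a large ball, and use one unit of time at each end to fix the endpoints. For any $\eta'>0$ and all large $U$, this gives
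$$\inf_{|x|\le1}\mathbb P_x\Big(\frac1U\int_0^Uf(W_r)\,dr>\int f\varphi^2-\frac\eta2,\ |W_U|<1\Big)\ge e^{-U(E(\varphi)+\eta')}.$$
The event is open in path space. By Donsker's theorem and compactness, the rescaled walk satisfies the same bound up to a factor $1/2$, uniformly in its starting point in the unit ball. Iterating with the Markov property, and letting $U\to\infty$ and $\eta'\to0$, gives (6.1).

**Choice of profile.** There are three cases.

| Case | $\mu$ | $h$ | $F_*(v)$ | $t_*$ | $K$ |
|---|---|---|---|---|---|
| $t_\infty>0$ | $c_n$ | $1$ | $F(v)$ | $t_\infty$ | $J(t_\infty)$ |
| $t_\infty=0$, $d\le6$ | $c_n$ | $t$ | $2v$ | $1$ | $K_d$ |
| $t_\infty=0$, $d\ge7$ | $\zeta$ | $1$ | $F(v)$ | $1$ | $K_d$ |

Let $\Lambda=(\mu/h)^{1/(d-2)}$. In each case, by Theorem 2,
$$\zeta\sim t_*h\mu,\qquad s\sim\frac{K\mu}{\gamma\Lambda^2},\qquad\Lambda^2\ge c\,\omega m.$$

Fix $\delta>0$. By continuity of $J$, by (3.5), or by the definition of $K_d$, there are $\varphi,v\in C_c^\infty$ with $v\ge0$ and
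$$\int\varphi^2F_*(v)-E(v)>t_*,\qquad E(\varphi)\le(1+\delta)K.$$
We may also require $\|\varphi\|_2\le1$ in the first two cases, and $v\le1$ in the first and third. Constants below may depend on $\varphi$ and $v$.

Put $\tau=\lfloor\mu\|\varphi\|_2^2/\gamma\rfloor$ and $u=hv(\cdot/\Lambda)$. For large $n$ we have $\tau\le n$ and $0\le u\le1$. Moreover $\mathcal E(u)\sim h\mu E(v)$, and $F(hv)/h\to F_*(v)$ uniformly. By (6.1) with $f=F_*(v)$, there is $\eta>0$ such that the event
$$\gamma\sum_{k<\tau}F(u(S_k))-\mathcal E(u)\ge(1+\eta)\zeta\tag{6.2}$$
has probability at least $e^{-(1+\delta+o(1))s}$. It remains to show that (6.2) and $\Omega$ together imply $\operatorname{Cap}(R_n)\le c_n-\zeta$.

**A test function.** Let $\mathcal I$ be the set of regular $i$ with $(i+1)m\le\tau$. For $i\in\mathcal I$ set
$$w_i=\frac{(Ge_i-q)_+}{1-q},\qquad\chi_i=\max_{A_i}(1-u).$$
Outside $B(y_i,\rho)$ we have $Ge_i\le Cc_m\rho^{2-d}\le q$, so $w_i$ vanishes there. Also
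$$w_i=1\text{ on }A_i,\qquad\mathcal E(w_i)\le(1-q)^{-2}\kappa_i,\qquad\|w_i\|_1\le Cc_m\rho^2.$$

Let $w=\max_i\chi_iw_i$. Comparing edge by edge gives $\mathcal E(w)\le\sum_i\chi_i^2\mathcal E(w_i)$. Since $u+w\ge1$ on $\bigcup_{\mathcal I}A_i$, (2.1) gives
$$\operatorname{Cap}\Big(\bigcup_{\mathcal I}A_i\Big)\le\mathcal E(u)+2\|(1-P)u\|_\infty\|w\|_1+(1-q)^{-2}\sum_{\mathcal I}\chi_i^2\kappa_i.$$
The middle term is at most $Ch\Lambda^{-2}(\tau/m)c_m\rho^2\le C\zeta L^4/\omega=o(\zeta)$. Removing the factor $(1-q)^{-2}$ costs $O(qNc_m)=o(\zeta)$.

We have $\chi_i^2=1-\min_{A_i}F(u)$. Adding the other blocks by subadditivity and using Lemma 6(b), we get
$$\operatorname{Cap}(R_n)\le c_n+\mathcal E(u)-\sum_{\mathcal I}\kappa_i\min_{A_i}F(u)+o(\zeta).$$
Now $F(u)\le\min(1,Ch)$, and its oscillation on a regular block is $O(hL\ell/\Lambda)=o(h)$. Regular blocks have $\kappa_i\sim\gamma m$, there are only $o(Z)$ irregular blocks, and $h\gamma\tau\le C\zeta$. So the last sum is at least $\gamma\sum_{k<\tau}F(u(S_k))-o(\zeta)$. By (6.2), $\operatorname{Cap}(R_n)\le c_n-\zeta$ for large $n$.

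Since $\Omega^c$ is negligible and $\delta$ is arbitrary, Theorem 1 holds when $t_\infty<1$.

## 7. Very small capacity, and Corollary 4

Suppose now that $t_\infty=1$, that is, $1\ll x_n\ll c_n$. By Theorem 2(d), we must show that the logarithm of the probability is asymptotic to $-\lambda_*nx_n^{-2/(d-2)}$.

For the lower bound, confine the walk to the ball of radius $r=((1-\delta)a_dx_n)^{1/(d-2)}$. Its discrete capacity is asymptotic to $r^{d-2}/a_d=(1-\delta)x_n$ [LL]. Since $1\ll r\ll\sqrt n$, the standard confinement estimate gives probability
$$\exp\big\{-(1+o(1))\lambda_*n\,((1-\delta)x_n)^{-2/(d-2)}\big\}.$$
Now let $\delta\to0$.

For the upper bound, fix $\eta\in(0,1)$ and let $k$ be the least integer with $\eta c_k\ge x_n$. Then $k\to\infty$ and $c_k\sim x_n/\eta$. Also $n/k\to\infty$, because $c_n\le\lceil n/k\rceil c_k$. By monotonicity, independence and the case already proved,
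$$\log\mathbb P(\operatorname{Cap}(R_n)\le x_n)\le\lfloor n/k\rfloor\log\mathbb P(\operatorname{Cap}(R_k)\le\eta c_k)\sim-nx_n^{-2/(d-2)}\,\eta^{2/(d-2)}J(1-\eta).$$
Let $\eta\to0$ and use Theorem 2(d). This completes the proof of Theorem 1. ∎

**Proof of Corollary 4.** Suppose that $Y_n\ge0$, $s_n\to\infty$, and $s_n^{-1}\log\mathbb P(Y_n\le y)\to-I(y)$ for all $y>0$, with $I$ continuous. Splitting the values of $Y_n$ into short intervals gives
$$s_n^{-1}\log\mathbb Ee^{-\beta s_nY_n}\to-\inf_{y>0}\{\beta y+I(y)\}.$$
For the first statement take $s_n=n^{1-2/d}$ and $Y_n=\operatorname{Cap}(R_n)/s_n$. By Corollary 3(iii), $I(y)=\lambda_*y^{-2/(d-2)}$, and minimizing gives the stated constant.

For the second take $s_n=T_n$ and $Y_n=\operatorname{Cap}(R_n)/c_n$. Then $I(y)=J(1-y)$ for $y<1$, and $I(y)=0$ for $y\ge1$ because $J(0+)=0$. The assertions about $\beta_c$ follow from Theorem 2(b) and (c). ∎
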